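\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ddc}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ca}{\mathcal C}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\EE}{\mathcal E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rea}{Re}
\title{Calabi flow on K\"ahler manifolds with\\ pseudoeffective canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

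\begin{abstract}
We describe the limits at infinite time of the weak Calabi flow on a compact
K\"ahler manifold with pseudoeffective canonical bundle. The dimension, the
K\"ahler class and the initial potential are arbitrary, and no bound on
curvature, entropy or Sobolev constants is assumed. Along a subsequence of any
sequence of times, the flow converges to a current which is a smooth constant
scalar curvature K\"ahler metric on a Zariski open set. Its scalar curvature
depends only on the class, and its volume has a uniform positive lower bound.
Volume is lost exactly when the class contains no smooth metric of constant
scalar curvature. The main analytic result is a regularity theorem for limits
of K\"ahler metrics whose scalar curvature is controlled from above only
in $L^2$.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Donaldson \cite{Don1} predicted that the Calabi flow should find a canonical
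metric even when its K\"ahler class contains none, at the price of a
degeneration of the underlying space. We prove a form of this prediction for
all compact K\"ahler manifolds with pseudoeffective canonical bundle.

Let $(M,\omega)$ be a compact connected K\"ahler manifold of dimension
$n\geq2$, with $\Omega=[\omega]$ and $V=\int_M\omega^n$. Let $\HH$ be the space
of smooth $\varphi$ with $\omega_\varphi=\omega+\ddc\varphi>0$. We write
$S_\varphi$ for the complex scalar curvature and $\bar S$ for its average. The
Calabi flow and the Calabi energy are
\[
\partial_t\varphi=S_\varphi-\bar S,\qquad
\Ca(\varphi)=\frac1V\int_M(S_\varphi-\bar S)^2\omega_\varphi^n .
\]
The smooth flow can become singular in finite time \cite{OAI}. We therefore
work with the \emph{weak Calabi flow} of Streets \cite{Str} and
Berman--Darvas--Lu \cite{BDL1}. This is the gradient flow of the K-energy on
the completion $\EE^2$ of $\HH$. It exists for all time, and it coincides with
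the smooth flow as long as the latter exists \cite[Proposition 6.1]{BDL1}.

Our only hypothesis is that
\begin{equation}\label{eq:psef}
c_1(K_M)\ \text{contains a closed positive current}.
\end{equation}
For projective $M$ this says that $M$ is not uniruled \cite{BDPP}. It holds
whenever the Kodaira dimension is nonnegative. Such manifolds can have
unstable K\"ahler classes, even when $K_M$ is ample \cite{Ross}.

If $\Omega$ contains a constant scalar curvature K\"ahler (cscK) metric, the
weak flow converges to one \cite{BDL1,BDL2}. Otherwise it leaves every bounded
subset of $\EE^2$. Xia \cite{Xia} determined its asymptotic speed and an
optimal destabilizing ray; see also K.~Zhang \cite{Zh}. Hisamoto \cite{His}
proved that this speed is $\inf_\HH\Ca^{1/2}$ and, for polarized manifolds,
that Donaldson's lower bound \cite{Don2} is sharp. These results concern the
space of potentials and do not produce a limiting metric.

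Limiting metrics in unstable classes have been found under further
assumptions. Chen--Sun \cite{CS} treat complex structures near a cscK one.
Sz\'ekelyhidi \cite{Sz} treats symmetric metrics on a ruled surface, where the
flow breaks the surface into complete extremal pieces. Li--Wang--Zheng
\cite{LWZ1} consider global smooth flows on polarized surfaces $(M,L)$ with
uniformly bounded Sobolev constants, $\chi(\mathcal O_M)=1$ and
$c_1(M)\cdot c_1(L)>0$. They prove convergence to a unique extremal orbifold;
see also \cite{LWZ2}. Their paper was our starting point. Its Sobolev bound
excludes Sz\'ekelyhidi's cusps, and its numerical condition excludes
\eqref{eq:psef}.

\begin{theorem}[Limits of the Calabi flow]\label{thm:main}
Assume \eqref{eq:psef}. There are a constant $\sigma$, depending only on
$(M,\Omega)$, and a constant $c>0$, depending only on $(M,\omega)$, with the
following properties. Let $\omega(t)=\omega_{\varphi_t}$ be the weak Calabi
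flow from any potential in $\EE^2$, and let $t_j\to\infty$. After passing to a
subsequence, $\omega(t_j)$ converges weakly to a closed positive current $T$
such that:
\begin{enumerate}[font=\normalfont\bfseries]
\item \textbf{\upshape Regularity.} On a nonempty Zariski open set
$U\subset M$, the current $T$ is a smooth K\"ahler metric of constant scalar
curvature $\sigma$.
\item \textbf{\upshape Volume.} The measures $\omega(t_j)^n$ converge weakly to
$T^n$ on $U$, and $cV\leq\int_UT^n\leq V$.
\item \textbf{\upshape Scalar curvature.} We have
$\sigma=\bar S+\lim_{t\to\infty}t^{-1}\sup_M\varphi_t\geq\bar S$. Equality
$\sigma=\bar S$ holds if and only if $\inf_\HH\Ca=0$.
\item \textbf{\upshape Stability and existence.} If $\Omega$ contains a cscK
metric, then $T$ is a smooth cscK metric on $M$. Otherwise $\int_UT^n<V$, and
$T$ has Lelong number at least $c$ along a nonempty analytic subset.
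\end{enumerate}
\end{theorem}

No diffeomorphisms are applied to the flow. Thus one piece of the limit is
always a Zariski open part of $M$ with its own complex structure, and the rest
of the volume concentrates on an analytic subset. Similar behaviour is known
or conjectured for the $J$-flow, which is of second order \cite{FLSW,DMS}. We
do not prove that $T$ is independent of the subsequence, or that $T$ is
complete near its singularities.

The analytic core is the following theorem. Put $\mu=\omega^n/V$ and
$\mu_\varphi=\omega_\varphi^n/V$. We call $\varphi\in\HH$
\emph{$\Lambda$-admissible} if
\begin{equation}\label{eq:adm}
\sup_M\varphi=0,\qquad S_\varphi\geq-\Lambda+\varphi\quad\text{on }M.
\end{equation}

\begin{theorem}[Regularity of limits]\label{thm:reg}
Assume \eqref{eq:psef}. Let $\varphi_j$ be $\Lambda$-admissible potentials
converging to $\Phi$ in $L^1$. Suppose that
\begin{equation}\label{eq:hyp}
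\int_M(|S_{\varphi_j}|-\Lambda)_+^2\,d\mu_{\varphi_j}\to0,\qquad
S_{\varphi_j}\to\sigma\ \text{ in $\mu$-measure},
\end{equation}
for a constant $\sigma$. Then $\omega_\Phi$ is a smooth K\"ahler metric of
scalar curvature $\sigma$ on a nonempty Zariski open set $U$. Its volume is at
least $c(\omega,\Lambda)>0$, and along a subsequence
$\mu_{\varphi_j}\to\mu_\Phi$ weakly on $U$.
\end{theorem}

The estimates of Chen--Cheng \cite{CC1,CC2} require bounds on the entropy and
on the scalar curvature. An entropy bound is also part of their extension to
degenerating classes in \cite{Liu}. Neither bound is available here. In an
unstable class the entropy grows linearly along the flow. Moreover the $L^2$
norm of $S$ is supercritical for $n\geq3$, so \eqref{eq:hyp} allows small
bubbles anywhere in $M$.

The proof of Theorem~\ref{thm:reg} has two parts. Hypothesis \eqref{eq:psef}
keeps a definite amount of volume from concentrating. An auxiliary
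Monge--Amp\`ere equation converts this volume into a barrier, and the barrier
replaces the entropy bound in the Laplacian estimate of Chen--Cheng. We then
cut out the bubbles. The cutoff functions are built from the excess of scalar
curvature, and Calabi's $L^2$ bound for the Ricci curvature controls their
derivatives. We pass to the limit in a truncated Bochner inequality, and run
Moser's iteration on the limit only.

To apply this to the flow, we shadow it for all time by smooth implicit Euler
steps. Their increments $X_k$ satisfy, up to small errors,
$X_k\leq S-\bar S\leq X_{k+1}$. Hence the average of $X_k$ can decrease only
slowly. A slow decrease would give uncountably many atoms to the limiting
distribution of the scalar curvature. So the averages converge, and this
yields \eqref{eq:adm} and \eqref{eq:hyp}.

Section~\ref{sec:pre} lists the known results we use.
Section~\ref{sec:steps} constructs the implicit steps, and does not use
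\eqref{eq:psef}. Sections~\ref{sec:est} and~\ref{sec:reg} prove
Theorem~\ref{thm:reg}. Section~\ref{sec:conv} proves Theorem~\ref{thm:main},
and Section~\ref{sec:ex} gives an example.

\section{Preliminaries}\label{sec:pre}

This section fixes the notation and states the results quoted from the
literature.

\subsection{Notation}

For $\varphi\in\HH$ we put
\[
\mu_\varphi=e^F\mu,\qquad m=\tr_\omega\omega_\varphi,\qquad
Y=\tr_{\omega_\varphi}\omega,\qquad s_\varphi=S_\varphi-\bar S .
\]
The operators $\Delta=\tr_{\omega_\varphi}\ddc$ and $\nabla$, and pointwise
norms, refer to $\omega_\varphi$. They are normalized by
$\int f\Delta f\,d\mu_\varphi=-\int|\nabla f|^2d\mu_\varphi$. We write
$\|\cdot\|_\varphi$ and $\langle\cdot,\cdot\rangle_\varphi$ for the norm and
inner product of $L^2(\mu_\varphi)$. We have
\[
\Delta F=-S_\varphi+\tr_{\omega_\varphi}\Ric(\omega),\quad
\Delta\varphi=n-Y,\quad m\leq e^FY^{n-1},\quad Y\leq e^{-F}m^{n-1}.
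\]
Fix $C_0=C_0(\omega)$ such that $-C_0\omega\leq\Ric(\omega)\leq C_0\omega$ and
such that the Aubin--Yau inequality reads
\begin{equation}\label{eq:AY}
\Delta\log m\geq m^{-1}\Delta_\omega F-C_0Y .
\end{equation}
Integration by parts gives $\|\ddc f\|_\varphi=\|\Delta f\|_\varphi$. By
Calabi's identity, $\|\Ric(\omega_\varphi)\|_\varphi^2-\|S_\varphi\|^2_\varphi$
depends only on $\Omega$.

\subsection{Pluripotential theory}

The $\omega$-plurisubharmonic ($\omega$-psh) functions with $\sup u=0$ form a
compact subset of $L^q(\mu)$ for every $q<\infty$. By Skoda and Tian we can fix
$a\in(0,1]$ such that $\int e^{-4au}d\mu\leq C$ for all of them. By
Ko\l odziej's estimate, an $L^2$ bound for the density of a Monge--Amp\`ere
equation in a fixed K\"ahler class bounds the oscillation of its solution. See
\cite{GZ} for these facts.

Let $u_j\to u$ in $L^1$ be $A\omega$-psh for a fixed $A$, and let $N>0$. The
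points near which $e^{-2Nu}$ is integrable form a nonempty Zariski open set. On
that set $e^{-Nu_j}$ is bounded in $L^1_{\rm loc}$, by Demailly--Koll\'ar
\cite{DK}.

\subsection{The space of potentials and the weak flow}

Let $E$ and $J_\alpha$, for a closed real $(1,1)$-form $\alpha$, be the
functionals vanishing at $0$ with differentials $\mu_\varphi$ and
$(\tr_{\omega_\varphi}\alpha-\bar\alpha)\mu_\varphi$. Here $\bar\alpha$ is the
average of the trace. The K-energy is $\MM=\Ent-J_{\Ric(\omega)}$, where
$\Ent(\varphi)=\int F\,d\mu_\varphi\geq0$. We have $J_\omega\geq0$ and
\begin{equation}\label{eq:Jbound}
|J_{\Ric(\omega)}(\varphi)|\leq C\int(\sup\varphi-\varphi)\,d\mu_\varphi .
\end{equation}

We use the distances $d_1\leq d_2=d$ of Darvas \cite{Dar1,Dar2}. The space
$(\EE^2,d)$ is complete and CAT(0). Convergence in it implies convergence in
$L^1$ and of $E$, and
\begin{equation}\label{eq:d1}
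\int|u-w|\,d\mu_u\leq Cd(u,w),\qquad |\sup u|\leq C(1+d(0,u)).
\end{equation}
For K\"ahler potentials $y,\psi$ of class $C^2$, let $v_\psi(y)$ be the
terminal velocity of the weak geodesic $[0,1]\to\EE^2$ from $y$ to $\psi$. The
initial velocity of the geodesic from $\psi$ to $y$ is then $-v_\psi(y)$. For
$p=1,2$ we have \cite[Section 4]{Dar1}
\begin{equation}\label{eq:vel}
\begin{gathered}
\psi-y\leq v_\psi(y)\leq\sup(\psi-y),\\
\|v_\psi(y)\|_{L^p(\mu_\psi)}=d_p(y,\psi),\qquad
\int v_\psi(y)\,d\mu_\psi=E(\psi)-E(y).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:cos}
For $y,z,\psi\in\HH$ we have $\|v_\psi(y)-v_\psi(z)\|_\psi\leq d(y,z)$.
\end{lemma}
\begin{proof}
Let $y_\delta,z_\delta$ be the points at parameter $\delta$ on the geodesics
from $\psi$ to $y$ and $z$. The CAT(0) property gives
$d(y_\delta,z_\delta)\leq\delta\,d(y,z)$. The Pythagorean formula and the
distance estimate for ordered potentials \cite{Dar1} give
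\[
d(y_\delta,z_\delta)^2\geq\int(y_\delta-z_\delta)_+^2\,d\mu_{y_\delta}
+\int(z_\delta-y_\delta)_+^2\,d\mu_{z_\delta}.
\]
The geodesics are $C^{1,1}$ \cite{CTW}. So $(z_\delta-y_\delta)/\delta$
converges uniformly to $v_\psi(y)-v_\psi(z)$, and both measures converge weakly
to $\mu_\psi$. Divide by $\delta^2$ and let $\delta\to0$.
\end{proof}

The K-energy extends to $\EE^1$. It is lower semicontinuous and convex along
weak geodesics, and every $u\in\EE^p$, $p=1,2$, is a $d_p$-limit of potentials
in $\HH$ whose K-energies converge to $\MM(u)$ \cite{BB,BDL1}. For
$\psi,z\in\HH$, and for $\alpha=0$ or $\alpha$ K\"ahler, the supporting
inequality \cite[Lemma 3.3]{BDL2} is
\begin{equation}\label{eq:supp}
(\MM+J_\alpha)(z)\geq(\MM+J_\alpha)(\psi)
+\langle s_\psi-\tr_{\omega_\psi}\alpha+\bar\alpha,\ v_\psi(z)\rangle_\psi .
\end{equation}
Let $|\partial\MM|(u)$ be the least $b\in[0,\infty]$ such that
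$\MM\geq\MM(u)-b\,d(u,\cdot)$. By \eqref{eq:supp},
$|\partial\MM|(\psi)\leq\|s_\psi\|_\psi$ for $\psi\in\HH$.

The next facts hold for lower semicontinuous convex functionals on complete
CAT(0) spaces \cite{AGS,Bac}. The \emph{resolvent} $R_\tau y$ is the minimizer
of $\MM+d(y,\cdot)^2/2\tau$. The map $R_\tau$ is $1$-Lipschitz,
$|\partial\MM|(R_1y)\leq d(y,R_1y)$, and
\begin{equation}\label{eq:devi}
d(R_1y,z)^2-d(y,z)^2+d(y,R_1y)^2\leq2\big(\MM(z)-\MM(R_1y)\big).
\end{equation}
Along the weak flow, $b(t)=|\partial\MM|(\varphi_t)$ is finite and
nonincreasing for $t>0$, and $\MM(\varphi_t)\to\inf\MM$. The flow has speed
$b(t)$, and for almost every $t$,
\begin{equation}\label{eq:evi}
\frac{d}{dt}\MM(\varphi_t)=-b(t)^2,\qquad
\frac{d}{dt}d(\varphi_t,z)^2\leq2\big(\MM(z)-\MM(\varphi_t)\big).
\end{equation}

\subsection{Two regularity theorems}

\begin{theorem}[Chen--Cheng \cite{CC1,CC2}]\label{thm:CC}
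Let $\varphi\in\HH$ satisfy $\Delta F=-f+\tr_{\omega_\varphi}\alpha$, where
$\alpha$ is a closed form in a fixed bounded subset of $C^\infty$. Then bounds
for $\Ent(\varphi)$ and $\|f\|_\infty$ give a bound for
$\|\varphi-\sup\varphi\|_{C^{3,1/2}}$ and a positive lower bound for
$\omega_\varphi$. Moreover, every minimizer of $\MM$ on $\EE^1$ is a smooth
cscK potential.
\end{theorem}

\begin{theorem}[{Li--Li--Zhang \cite[Theorem 1.2]{LLZ}}]\label{thm:LLZ}
Let $u$ be a psh weak solution of $\det(u_{i\bar k})=f$ on a domain in
$\mathbb C^n$, where $f\in C^{1/2}$ has a positive lower bound. If
$u\in C^{1,\beta}$ with $1-\frac1{5n-2}<\beta<1$, then $u\in C^{2,1/2}$.
\end{theorem}

\section{Smooth approximation of the weak flow}\label{sec:steps}

We approximate the resolvent by smooth metrics whose scalar curvature is under
pointwise control. We use these metrics first to study minimizing sequences of
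$\Ca$, and then to shadow the flow.

\subsection{Implicit steps}

Smooth approximate resolvents were constructed by Hisamoto \cite{His}, using
$\eps$-geodesics and Leray--Schauder degree. The proof below uses the same kind
of homotopy. We give it in full because we need the pointwise inequalities and
the linear growth in $\tau$.

\begin{proposition}\label{prop:step}
Let $y\in\HH$, $\tau\geq1$ and $0<\eps\leq1$. There is $\psi\in\HH$ with
$E(\psi)=E(y)$ such that $r=\tau s_\psi$ satisfies
\begin{equation}\label{eq:step}
\|r-v_\psi(y)\|_\psi\leq\eps,\qquad
\psi-y-\eps\leq r\leq\sup(\psi-y)+\eps .
\end{equation}
Moreover $\|\psi-y\|_\infty\leq C(\omega_y)\tau$, $d(\psi,R_\tau y)\leq2\eps$,
and
\begin{equation}\label{eq:drop}
\MM(\psi)\leq\MM(y)-\tau^{-1}\big(d(y,\psi)^2-\eps\,d(y,\psi)\big).
\end{equation}
\end{proposition}

\begin{proof}
Changing the reference metric, we may assume $y=0$. Put $N=C_0+1$. For
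$\lambda\in[0,1]$ consider the equation
\begin{equation}\label{eq:path}
\Delta F=\lambda\big(\tr_{\omega_\psi}\Ric(\omega)-\bar S-r/\tau\big)
+(1-\lambda)N(n-Y),
\end{equation}
where $F,Y,\Delta$ refer to $\psi$. At $\lambda=1$ it says $r=\tau s_\psi$.

\smallskip\noindent\textit{Step 1: an a priori estimate.}
Suppose that $\psi\in\HH$ solves \eqref{eq:path}, that $E(\psi)=0$, and that
$r$ is a function satisfying \eqref{eq:step}. Constants in this step depend
only on $\omega$. If $\lambda=0$, then $F-N\psi$ is constant, and the maximum
principle gives $\psi=0$. Let $\lambda>0$ and
$\alpha=(1-\lambda)(\Ric(\omega)+N\omega)$. Then \eqref{eq:path} reads
$s_\psi-\tr_{\omega_\psi}\alpha+\bar\alpha=\lambda r/\tau$, and
\[
\MM+J_\alpha=\Ent-\lambda J_{\Ric(\omega)}+(1-\lambda)NJ_\omega .
\]
Write $d=d(0,\psi)$. Apply \eqref{eq:supp} with $z=0$, and use
\eqref{eq:Jbound} and \eqref{eq:d1}. This gives
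\[
\Ent(\psi)+\frac\lambda\tau(d^2-d)\leq\lambda C(1+d).
\]
So $d$, $\Ent(\psi)$, $\sup\psi$ and $\int|\varphi|\,d\mu_\psi$ are at most
$C\tau$, where $\varphi=\psi-\sup\psi$. In particular $r/\tau\leq C$. Hence
there is $A$ with $\Delta(F-A\varphi)\geq Y-C$.

We now use an auxiliary Monge--Amp\`ere equation, as in \cite{CC1,GPT}. Given
a small $\eps_*>0$, Chebyshev's inequality gives $k\leq C\tau/\eps_*$ with
$\mu_\psi\{F-A\varphi>k\}\leq\eps_*$. Choose a smooth $\kappa:M\to[0,1]$ equal
to $0$ where $F-A\varphi\leq k$ and to $1$ where $F-A\varphi\geq k+1$. By Yau's
theorem there is $\xi\in\HH$ with $\sup\xi=0$ and
$\mu_\xi=c(\kappa+\eps_*)\mu_\psi$. Here $c\geq1/(2\eps_*)$. Where $\kappa=1$,
the arithmetic--geometric mean inequality gives
\[
\Delta(F-A\varphi+a\xi)\geq an(2\eps_*)^{-1/n}-C .
\]
Fix $\eps_*$ so that this is positive. The maximum principle gives
$F\leq A\varphi-a\xi+k+1$.

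Solve $\mu_u=c'e^{-a\xi}\mu$ with $\sup u=0$. Then $c'\geq1/C$, and
$\|u\|_\infty\leq C$ by Ko\l odziej's estimate. At a minimum point of
$\varphi-u$ we have $F\geq-a\xi-C$, and hence $A\varphi\geq-k-C$. Thus
$\varphi\geq-C\tau$ on $M$. Since $E(\psi)=0$, we get
$\|\psi\|_\infty\leq C\tau$, and then $\|r\|_\infty\leq C\tau$.
Theorem~\ref{thm:CC} now gives $R=R(\omega,\tau)$ such that
$\psi-\int\psi\,d\mu$ lies in the open set
\[
\mathcal O=\Big\{u\in C^{2,1/2}(M):\ \int u\,d\mu=0,\quad
\|u\|_{C^{2,1/2}}<R,\quad \omega_u>\omega/R\Big\}.
\]

\smallskip\noindent\textit{Step 2: the degree argument.}
For $\psi\in\overline{\mathcal O}$, let $\gamma_s$ be the geodesic from $0$ to
$\psi$ and put $q_\delta(\psi)=(\psi-\gamma_{1-\delta})/\delta$. By the
comparison principle, $q_\delta$ is a continuous map into $C^0(M)$. By
convexity in $s$, $q_\delta(\psi)\geq\psi$, and $q_\delta(\psi)$ increases to
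$v_\psi(0)$ as $\delta\downarrow0$. The quantities
\[
\int\big(v_\psi(0)-q_\delta(\psi)\big)\,d\mu_\psi
=E(\psi)-\int q_\delta(\psi)\,d\mu_\psi
\]
are continuous in $\psi$ on the $C^2$-compact set $\overline{\mathcal O}$. They
decrease to zero, and do so uniformly by Dini's theorem. The integrands are
uniformly bounded, so we can fix $\delta$ with
$\|v_\psi(0)-q_\delta(\psi)\|_\psi\leq\eps/8$ on $\overline{\mathcal O}$. Next
fix a smoothing operator which moves the functions in the compact family
$q_\delta(\overline{\mathcal O})$ by at most $\eps/8$ in $C^0$. Let $r(\psi)$ be
the smoothed function minus its $\mu_\psi$-average. Then $r(\psi)$ satisfies
\eqref{eq:step} for the potential $\psi-E(\psi)$.

Given $\psi\in\overline{\mathcal O}$, regard \eqref{eq:path}, with $r=r(\psi)$,
as a linear equation for an unknown $F\in C^{2,1/2}$. It is solvable because
its right side has $\mu_\psi$-average zero. Let $\mathcal T_\lambda(\psi)$ be
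the potential of $\mu$-average zero whose volume form is proportional to
$e^F\mu$. By Yau's theorem and Schauder estimates, $\mathcal T_\lambda$ is a
compact continuous homotopy. Its fixed points are smooth, and by Step~1 none
lies on $\partial\mathcal O$. At $\lambda=0$ we deform $N$ to $0$. The only
fixed point remains $0$, and the map becomes constant. So the Leray--Schauder
degree is one, and $\mathcal T_1$ has a fixed point. Subtracting its energy
gives $\psi$.

\smallskip\noindent\textit{Step 3: comparison with the resolvent.}
Taking $z=y$ and $\alpha=0$ in \eqref{eq:supp} gives \eqref{eq:drop}. For any
$z\in\HH$, \eqref{eq:supp}, \eqref{eq:step} and Lemma~\ref{lem:cos} give
\[
\MM(z)+\frac{d(y,z)^2}{2\tau}\geq\MM(\psi)+\frac{d(y,\psi)^2}{2\tau}
+\frac{d(z,\psi)^2-2\eps\,d(z,\psi)}{2\tau}.
\]
This extends to $z\in\EE^2$ by approximation. The choice $z=R_\tau y$ gives
$d(\psi,R_\tau y)\leq2\eps$.
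\end{proof}

\subsection{Minimizing sequences}

Let $\varphi_t$ be a weak flow and put $B=\lim_{t\to\infty}b(t)$. The
definition of $b(t)$ gives, for every $\eps>0$,
\begin{equation}\label{eq:lower}
\MM(z)\geq-(B+\eps)\,d(0,z)-C_\eps\qquad(z\in\EE^2).
\end{equation}
Call a sequence $(z_j,t_j)$ with $t_j\to\infty$ \emph{steepest} if
\[
d(0,z_j)\leq Bt_j+o(t_j),\qquad \MM(z_j)\leq-B^2t_j+o(t_j).
\]
By \eqref{eq:lower}, both inequalities are then equalities. The flow is
steepest. Comparing any $z$ with $\varphi_t$ as $t\to\infty$ gives
$|\partial\MM|(z)\geq B$. So $B=\inf|\partial\MM|$ is independent of the flow,
and $\Ca\geq B^2$ on $\HH$.

Let $x_\tau$ be given by Proposition~\ref{prop:step} with $y=0$ and $\eps=1$.
From \eqref{eq:drop} and \eqref{eq:lower} we get
$d(0,x_\tau)\leq B\tau+o(\tau)$. From \eqref{eq:step} we get
$B\tau\leq\tau\Ca(x_\tau)^{1/2}\leq d(0,x_\tau)+1$. Hence
\begin{equation}\label{eq:central}
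(x_\tau,\tau)\ \text{is steepest},\qquad \Ca(x_\tau)\to B^2,\qquad
\|x_\tau\|_\infty\leq\Lambda_0\tau ,
\end{equation}
with $\Lambda_0=\Lambda_0(\omega)$. In particular $B^2=\inf_\HH\Ca$, as proved
in \cite{His}. The convexity argument in the next lemma is standard; compare
\cite{CL,Xia}.

\begin{lemma}\label{lem:theta}
There is $\theta\geq0$, depending only on $\Omega$, such that
$t_j^{-1}\sup z_j\to\theta$ for every steepest sequence. We have $\theta=0$ if
and only if $B=0$.
\end{lemma}
\begin{proof}
The geodesic $\gamma_s$ from $0$ to $z$ satisfies
$z-(1-s)\sup z\leq\gamma_s\leq sz$. So $\sup\gamma_s=s\sup z$. Let $z_j'$ be
the point at parameter $1/t_j$ on the geodesic from $0$ to $z_j$. It suffices
to show that $z_j'$ is Cauchy. This is clear if $B=0$, so let $B>0$.

Suppose $t_i\leq t_j$, and let $y$ be the point at parameter $t_i/t_j$ on the
geodesic to $z_j$. By convexity, the midpoint of $y$ and $z_i$ has K-energy at
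most $-B^2t_i+o(t_i)$. By \eqref{eq:lower}, its distance from $0$ is at least
$Bt_i-o(t_i)$. The CAT(0) inequality gives $d(y,z_i)=o(t_i)$, and therefore
$d(z_i',z_j')\leq d(y,z_i)/t_i\to0$.

Interlacing two sequences shows that the limit $\ell$ is the same for all of
them. Put $\theta=\sup\ell$. Using $x_\tau$ we find $E(\ell)=0$ and
$d(0,\ell)=B$. So $\theta\geq0$, with equality exactly when $B=0$. A change of
reference metric changes $\sup z_j$ by a bounded amount, and so does not
affect $\theta$.
\end{proof}

\begin{lemma}\label{lem:law}
There is a probability measure $\nu$ on $\R$ with the following property. If
$\psi_j\in\HH$ and $\Ca(\psi_j)\to B^2$, then $(s_{\psi_j})_*\mu_{\psi_j}\to\nu$
weakly, and
\[
\|(s_{\psi_j}-\theta)_+\|_{\psi_j}+\|(-s_{\psi_j}-\Lambda_0)_+\|_{\psi_j}\to0 .
\]
\end{lemma}
\begin{proof}
Fix $j$ and put $w_\tau=-v_{\psi_j}(x_\tau)/\tau$. Let $\tau\to\infty$. By
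\eqref{eq:vel}, \eqref{eq:supp} and \eqref{eq:central},
\[
-\Lambda_0-o(1)\leq w_\tau\leq\theta+o(1),\qquad
\|w_\tau\|_{\psi_j}\to B,\qquad
\langle s_{\psi_j},w_\tau\rangle_{\psi_j}\geq B^2-o(1).
\]
Hence $\limsup_\tau\|s_{\psi_j}-w_\tau\|_{\psi_j}^2\leq\Ca(\psi_j)-B^2$. This
proves the second assertion. For $\lambda\in\R$,
\[
\int|w_\tau-\lambda|\,d\mu_{\psi_j}
=\tau^{-1}d_1(\psi_j+\lambda\tau,x_\tau)
=\tau^{-1}d_1(\lambda\tau,x_\tau)+o(1).
\]
The last expression is $1$-Lipschitz in $\lambda$ and does not involve
$\psi_j$. Fix, once and for all, a sequence of $\tau$ along which it converges
for every $\lambda$. Then the convex functions
$\lambda\mapsto\int|s_{\psi_j}-\lambda|\,d\mu_{\psi_j}$ converge to this limit
as $j\to\infty$. Their second derivatives are the measures
$2(s_{\psi_j})_*\mu_{\psi_j}$, which are tight. This proves the first assertion.
\end{proof}

\subsection{Shadowing the flow}

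\begin{lemma}\label{lem:shadow}
Let $t_0>0$ and $0<\eps\leq1$. There are $\psi_k\in\HH$, $k\geq0$, with
\[
d(\psi_k,\varphi_{t_0+k})\leq(b(t_0)^2-B^2)^{1/2}+\eps,
\]
such that $(\psi_k,k)$ is steepest and $\Ca(\psi_k)\to B^2$. The increments
$X_k=\psi_k-\psi_{k-1}$ satisfy
\begin{equation}\label{eq:sandwich}
\sup_M(X_k-s_{\psi_k})_+\to0,\qquad
\|(s_{\psi_k}-X_{k+1})_+\|_{\psi_k}\to0 .
\end{equation}
\end{lemma}
\begin{proof}
Let $y_0=\varphi_{t_0}$ and $y_{k+1}=R_1y_k$. Put $\delta_k=d(y_k,y_{k+1})$ and
$\delta_{-1}=b(t_0)$. Then $\delta_{k-1}\geq|\partial\MM|(y_k)\geq B$. We use
the error estimate of \cite{NSV} and \cite[Chapter 4]{AGS}. For $s\in[0,1]$ put
\[
\mathcal D(s)=(1-s)\,d(y_k,\varphi_{t_0+k+s})^2
+s\,d(y_{k+1},\varphi_{t_0+k+s})^2 .
\]
By \eqref{eq:devi} and \eqref{eq:evi},
$\mathcal D'\leq2(1-s)(\MM(y_k)-\MM(y_{k+1}))-\delta_k^2$. Therefore
\[
\mathcal D(1)-\mathcal D(0)\leq(\delta_{k-1}-\delta_k)\delta_k
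\leq\tfrac12(\delta_{k-1}^2-\delta_k^2).
\]
Summing gives $d(y_k,\varphi_{t_0+k})^2\leq b(t_0)^2-B^2$ for all $k$.

Choose $\psi_0\in\HH$ within $\eps/2$ of $y_0$. Obtain $\psi_k$ from
$\psi_{k-1}$ by Proposition~\ref{prop:step}, with $\tau=1$ and error
$2^{-k-2}\eps$. Since $R_1$ is $1$-Lipschitz, $d(\psi_k,y_k)\leq\eps$. For the
same reason $d(\psi_{k-1},\psi_k)$ decreases up to summable errors, and so has
a limit $B'$. By \eqref{eq:step}, $\Ca(\psi_k)\to B'^2$, so $B'\geq B$. By
\eqref{eq:drop},
\[
\MM(\psi_k)-\MM(\psi_{k+1})\geq B'^2-o(1).
\]
Since $d(0,\psi_k)\leq Bk+o(k)$, inequality \eqref{eq:lower} forces $B'=B$.
Thus the sequence is steepest.

The first part of \eqref{eq:sandwich} is contained in \eqref{eq:step}. For the
second, put $w=-v_{\psi_k}(\psi_{k+1})\leq X_{k+1}$. Both $w$ and $s_{\psi_k}$
have norm $B+o(1)$. By \eqref{eq:supp}, their inner product is at least
$B^2-o(1)$. Hence $\|s_{\psi_k}-w\|_{\psi_k}\to0$.
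\end{proof}

\section{Estimates for admissible potentials}\label{sec:est}

From now on we assume \eqref{eq:psef}. In this section $\varphi$ is
$\Lambda$-admissible, with $\Lambda\geq1$, and constants depend only on $\omega$
and $\Lambda$. No upper bound for the scalar curvature is used.

\subsection{The volume form}

Hypothesis \eqref{eq:psef} enters the paper only through the following lemma.

\begin{lemma}\label{lem:vol}
There is a quasi-psh function $\eta\leq0$, depending only on $\omega$, such that
$F\geq\eta-C$. Consequently:
\begin{enumerate}[label=\textup{(\alph*)}]
\item there are $k_0,c_0>0$ with $\mu_\varphi\{F\leq k_0\}\geq c_0$;
\item if $\varphi_j$ are $\Lambda$-admissible and $\mu_{\varphi_j}(A_j)\to0$,
then $\mu(A_j)\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Demailly's regularization \cite{Dem}, there is $\eta\leq0$ with
$-\Ric(\omega)+\ddc\eta\geq-\frac a2\omega$, which is smooth outside an analytic
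set and tends to $-\infty$ along it. Solve
\[
(\tfrac12\omega+\ddc\rho)^n=c\,e^{-2a\varphi}\omega^n,\qquad\sup\rho=0 .
\]
Then $c\geq1/C$ and $\|\rho\|_\infty\leq C$. The function
$H=F-\eta+a(\varphi-\rho)$ attains its minimum at a point where $\eta$ is
smooth. At that point
\[
0\leq\Delta H\leq\Lambda+|\varphi|+an-anc^{1/n}e^{-(F+2a\varphi)/n}.
\]
So $F+a\varphi\geq a|\varphi|-n\log(1+|\varphi|)-C\geq-C$ there. Hence
$H\geq-C$ on $M$, and $F\geq\eta-C$.

Since $\mu\{F>k\}\leq e^{-k}$, there is $k_0$ with
$\mu\{|F|\leq k_0\}\geq\frac12$. This gives (a) with $c_0=e^{-k_0}/2$. For (b),
note that $\mu(A_j)\leq\mu\{\eta<-k\}+e^{C+k}\mu_{\varphi_j}(A_j)$ for every
$k$.
\end{proof}

\subsection{A barrier}

Put $L=C_0+\Lambda+2$.

\begin{lemma}\label{lem:barrier}
There are a constant $A$ and a smooth $A\omega$-psh function $\varrho$, with
$-C\leq\sup\varrho\leq0$, such that $W=A\varphi-\varrho$ satisfies
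\[
W\geq|\varphi|,\qquad F\geq-C-W,\qquad -\Delta W\geq LY-C\quad\text{on }M,
\]
and $-\Delta W\geq LY+L$ on $\{F\geq k_0+1\}$.
\end{lemma}
\begin{proof}
Define $\delta\in(0,\frac12)$ by $(1-2\delta)^n=1-c_0/2$. Choose a smooth
$\kappa:M\to[0,1]$ equal to $0$ where $F\leq k_0$ and to $1$ where
$F\geq k_0+1$. Then $\int\kappa\,d\mu_\varphi\leq1-c_0$. By Yau's theorem we can
solve
\[
\omega'^n=\kappa\,\omega_\varphi^n+c\,e^{-a\varphi}\omega^n,\qquad
\omega'=(1-2\delta)\omega+\ddc\rho>0,\qquad\sup(\rho-\varphi)=0 .
\]
Comparing total masses gives $c\geq1/C$. At a point where $\rho=\varphi$ we have
$\omega'\leq\omega_\varphi$, so $\kappa e^F+ce^{-a\varphi}\leq e^F$. This forces
$\kappa<1$, hence $F\leq k_0+1$, and then $\varphi\geq-C$ at that point. Thus
$-C\leq\sup\rho\leq0$.

Put $A=L/\delta$ and $\varrho=A(1+\delta)\rho$. This function is $A\omega$-psh
because $(1+\delta)(1-2\delta)\leq1-\delta$. Since $\rho\leq\varphi\leq0$, we
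have $W\geq A\delta|\varphi|\geq|\varphi|$. Also
\[
-A^{-1}\Delta W\geq(1+\delta)\tr_{\omega_\varphi}\omega'+\delta Y-n ,
\]
and $\tr_{\omega_\varphi}\omega'\geq n$ where $\kappa=1$. This proves both
inequalities for $\Delta W$.

At a minimum point of $F+W$ we have $0\leq C+|\varphi|-(L-C_0)Y$. Hence
$F\geq-n\log(Y/n)\geq-C-|\varphi|\geq-C-W$ at that point. So $F+W\geq-C$ on $M$.
\end{proof}

\subsection{A weighted Laplacian estimate}

The next computation follows the $W^{2,p}$ estimate of Chen--Cheng \cite{CC1},
with the barrier in place of the potential.

\begin{proposition}\label{prop:W2p}
For every $p\geq1$ we have
$\int_Mm^pe^{-p(p+1)(F+2W)}\,d\mu_\varphi\leq C_p$.
\end{proposition}
\begin{proof}
Constants may now depend on $p$. Put
\[
u=m\,e^{-(p+1)(F+2W)},\qquad H=pF+2(p+1)W,
\]
so that $ue^F=me^{-H}$. Since $\varrho$ is $A\omega$-psh, $\Delta_\omega W\leq Am$.
Hence $m^{-1}\Delta_\omega F\geq(pm)^{-1}\Delta_\omega H-4A$. Together with
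\eqref{eq:AY}, \eqref{eq:adm} and Lemma~\ref{lem:barrier}, this gives
\[
\Delta\log u\geq\frac{\Delta_\omega H}{pm}+Y-C(1+|\varphi|).
\]
Multiply by $u^p$ and integrate against $\mu_\varphi$. The left side becomes
$-p\int u^p|\nabla\log u|^2d\mu_\varphi$. For the first term on the right,
integrate by parts with respect to $\omega$:
\begin{align*}
\int u^{p-1}e^{-H}\Delta_\omega H\,d\mu
&=\int u^{p-1}e^{-H}\big(|\nabla H|_\omega^2
-(p-1)\Rea\langle\nabla H,\nabla\log u\rangle_\omega\big)\,d\mu\\
&\geq-\frac{(p-1)^2}4\int u^p|\nabla\log u|^2\,d\mu_\varphi .
\end{align*}
Here we used $|\nabla f|_\omega^2\leq m|\nabla f|^2$. Since
$(p-1)^2/4p\leq p$, we obtain
\[
\int u^pY\,d\mu_\varphi\leq C\int u^p(1+|\varphi|)\,d\mu_\varphi .
\]
By Lemma~\ref{lem:barrier}, $H\geq|\varphi|-C$. Therefore
\[
Y\geq(ue^H)^{1/(n-1)}\geq C^{-1}(1+|\varphi|)\,u^{1/(n-1)} .
\]
So the region where $u$ is large can be absorbed on the left. On the remaining
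region $u^p\leq Cu$, and we conclude that
\[
\int u^p\,d\mu_\varphi\leq C\int(1+|\varphi|)\,u\,d\mu_\varphi
=C\int(1+|\varphi|)e^{-H}m\,d\mu\leq C\int m\,d\mu=Cn .\qedhere
\]
\end{proof}

\section{Regularity of the limit}\label{sec:reg}

Proposition~\ref{prop:W2p} gives no information where $F$ is large. We now
remove that region by cutoff functions, and prove Theorem~\ref{thm:reg}.

\subsection{Cutoff functions}

The constants in the next lemma involve no Sobolev or Poincar\'e inequality.

\begin{lemma}\label{lem:cut}
Let $\varphi\in\HH$, and let $e$ be a Lipschitz function with $\|e\|_\varphi<1$.
The equation
\[
-\Delta f+\tanh f=e
\]
has a unique solution $f=f[e]$, and it lies in $W^{3,p}$ for all $p<\infty$. The
map $e\mapsto f[e]$ is odd and order preserving, and
\begin{equation}\label{eq:fL2}
\|\ddc f\|_\varphi^2+\|\tanh f\|_\varphi^2+\|\nabla\tanh f\|_\varphi^2
\leq\|e\|_\varphi^2 .
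\end{equation}
If $e\geq0$, then
\begin{equation}\label{eq:fL4}
\int\frac{|\nabla f|^4}{(1+f)^4}\,d\mu_\varphi
\leq C(n)\big(\|e\|_\varphi+\|\Ric(\omega_\varphi)\|_\varphi\big)^2 .
\end{equation}
\end{lemma}
\begin{proof}
The functional $\int(\frac12|\nabla f|^2+\log\cosh f-ef)\,d\mu_\varphi$ is
coercive because $|\int e\,d\mu_\varphi|<1$. Its minimizer solves the equation.
Uniqueness and monotonicity follow from the maximum principle. Squaring the
equation and integrating gives \eqref{eq:fL2}.

Let $e\geq0$ and $u=1+f\geq1$. In unitary frames, and with respect to
$\mu_\varphi$, put
\[
I_1=\int\frac{|\nabla u|^4}{u^4},\qquad
I_2=\Rea\int\frac{u_{ik}u_{\bar i}u_{\bar k}}{u^3},\qquad
I_3=\int\frac{\sum|u_{ik}|^2}{u^2}.
\]
Let $K=\|e\|_\varphi+\|\Ric\|_\varphi$. Write $O$ for any term bounded by
$C(n)(K^2+KI_1^{1/2})$. By \eqref{eq:fL2} and $u\geq1$, the integrals of
$u^{-2}(\Delta u)^2$, $u^{-3}|\ddc u||\nabla u|^2$ and
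$u^{-2}|\Ric||\nabla u|^2$ are of this kind. Integrating the divergence of
$u^{-3}|\nabla u|^2u_{\bar k}$ gives $I_2=3I_1+O$. Integrating by parts in
$I_3$ and commuting derivatives gives
\[
I_3=2I_2-\int u^{-2}u_{\bar i}\big((\Delta u)_i+R_{i\bar k}u_k\big)=2I_2+O,
\]
after one more integration by parts. Therefore
\[
0\leq\int\sum\Big|\frac{u_{ik}}u-3\frac{u_iu_k}{u^2}\Big|^2
=I_3-6I_2+9I_1=-3I_1+O,
\]
which proves \eqref{eq:fL4}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}

We may assume $\Lambda\geq1$. Quantities with index $j$ refer to $\varphi_j$;
in particular $\omega_j=\omega_{\varphi_j}$ and $\mu_j=\mu_{\varphi_j}$. We pass
to subsequences without comment. Fix an exponent $p_0=p_0(n)$ that is large
enough for the finitely many applications of H\"older's inequality below.
Lebesgue and Sobolev spaces are taken with respect to $\omega$ unless another
measure is named.

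\smallskip\noindent\textit{Step 1: the open set.}
Let $W_j=A\varphi_j-\varrho_j$ be the barriers, and assume $\varrho_j\to\varrho$
in $L^1$. For a large $N$, let $U$ be the Zariski open set on which
$e^{-2N\varrho}$ is locally integrable. Since $W_j\leq-\varrho_j$, the functions
$e^{W_j}$ are bounded in $L^N_{\rm loc}(U)$.

Put $e_j=(|S_j|-\Lambda)_+$ and $h_j=f[e_j]\geq0$. On $\{F_j\geq k_0+1\}$,
\[
\Delta(F_j-W_j-h_j)\geq-\Lambda-1+(L-C_0)Y_j+L>0 .
\]
By the maximum principle,
\begin{equation}\label{eq:Fupper}
F_j\leq k_0+1+W_j+h_j\quad\text{on }M.
\end{equation}
Fix a coordinate ball $D\Subset U$; constants may now depend on $D$. On
$\Sigma_j=D\cap\{h_j\leq8\}$ we have $|F_j|\leq C+W_j$. Apply
Proposition~\ref{prop:W2p} with $p$ large, and then choose $N$ large, both in
terms of $n$ and $p_0$. H\"older's inequality and $Y\leq e^{-F}m^{n-1}$ show
that
\begin{equation}\label{eq:tame}
m_j,\quad Y_j,\quad e^{\pm F_j}\quad\text{are bounded in }L^{p_0}(\Sigma_j).
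\end{equation}
All local integrals below are taken over subsets of $\Sigma_j$. By
\eqref{eq:tame}, we can pass between norms for $\omega$ and for $\omega_j$ at
the cost of a small loss in the exponent.

\smallskip\noindent\textit{Step 2: correcting the volume form.}
Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on
$[2,\infty)$. Fix $\chi_0\in C_c^\infty(D)$ equal to $1$ on a smaller ball $D'$.
Put
\[
e_j'=\chi_0\,\zeta(h_j/4)(S_j-\sigma),\qquad f_j'=f[e_j'],\qquad
f_j=f[e_j+|e_j'|],\qquad\zeta_j=\zeta(f_j).
\]
By \eqref{eq:hyp} and \eqref{eq:tame}, $\|e_j'\|_{\varphi_j}\to0$. Monotonicity
gives $h_j\leq f_j$ and $|f_j'|\leq f_j$. By \eqref{eq:fL2},
$\mu_j\{f_j\geq1\}\to0$. By Lemma~\ref{lem:vol}(b), also $\mu\{f_j\geq1\}\to0$,
and $f_j'\to0$ in $\mu$-measure.

Calabi's identity bounds $\|\Ric(\omega_j)\|_{\varphi_j}$. So \eqref{eq:fL2} and
\eqref{eq:fL4} give
\begin{equation}\label{eq:zeta}
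\int_M\big(|\nabla\zeta_j|^4+|\ddc\zeta_j|^2\big)\,d\mu_j\leq C ,
\end{equation}
and the same holds for $\zeta(f_j/2)$. The integrand is supported in
$\{f_j\geq1\}$. Hence
\begin{equation}\label{eq:zeta0}
\nabla\zeta_j\to0\ \text{ in }L^q(\mu_j)\ (q<4),\qquad
\ddc\zeta_j\to0\ \text{ in }L^q(\mu_j)\ (q<2).
\end{equation}
By \eqref{eq:tame}, the forms $d\zeta_j$ and $\ddc\zeta_j$ also tend to zero in
$L^3(D)$ and $L^{3/2}(D)$ respectively.

Let $g_j$ be the matrix of $\omega_j$ in the coordinates of $D$, and put
$G_j=\log\det g_j-f_j'$. On $\Sigma_j'=D'\cap\{f_j<4\}\subset\Sigma_j$ we have
$e_j'=S_j-\sigma$. Therefore
\begin{equation}\label{eq:G}
\Delta G_j=-\sigma-\tanh f_j',\qquad
\Ric(\omega_j)=-\ddc G_j-\ddc f_j'\qquad\text{on }\Sigma_j' .
\end{equation}
The functions $e^{\pm G_j}$ are bounded in $L^{p_0}(\Sigma_j')$.

\smallskip\noindent\textit{Step 3: a Bochner inequality.}
We work on $\Sigma_j'$ and drop the index $j$. Following \cite{CC1}, put
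\[
Z=e^{G/2}|\nabla G|^2,\qquad P_{ik}=G_{ik}+\tfrac12G_iG_k,\qquad
Q_{i\bar k}=G_{i\bar k}.
\]
In the Bochner formula for $Z$, the term $G_{k\bar i}G_iG_{\bar k}$ produced by
the weight cancels the contribution of $-\ddc G$ to the Ricci term. What
remains is
\[
\Delta Z=e^{G/2}\Big(|P|^2+|Q|^2+2\Rea\langle\nabla\Delta G,\nabla G\rangle
-f'_{k\bar i}G_iG_{\bar k}\Big)+\tfrac12Z\Delta G .
\]
Also $Z_k=e^{G/2}(P_{ik}G_{\bar i}+Q_{k\bar i}G_i)$. The trace of $Q$ is bounded
by \eqref{eq:G}, so its operator norm is at most $(1-\frac1n)^{1/2}|Q|+C$.
Hence
\[
|\nabla Z|^2\leq Ze^{G/2}\Big(\big(2-\tfrac1{2n}\big)(|P|^2+|Q|^2)+C\Big).
\]
Let $\gamma=\frac{2n-1}{4n-1}<\frac12$, so that $(1-\gamma)(2-\frac1{2n})=1$. Put
$w=(1+Z)^\gamma$. The terms in $|P|^2+|Q|^2$ then have the right sign, and
\begin{equation}\label{eq:w}
\Delta w\geq-C(1+e^{G/2})\,w-\mathcal R,\qquad
\mathcal R=C|\ddc f'|\,w+Ce^{G/4}|\nabla\tanh f'| .
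\end{equation}

Next, $\Delta e^{G/2}=\frac14Z+\frac12e^{G/2}\Delta G$. Integrate this against
$\chi\,\zeta(f/2)$, with $0\leq\chi\in C_c^\infty(D')$. Note that
$|\Delta\chi|+|\nabla\chi|^2\leq CY$. By \eqref{eq:tame} and \eqref{eq:zeta},
$Z_j$ is bounded in $L^1(\mu_j)$ on $\{f_j\leq2\}$, locally in $D'$. On the same
sets, $w_j$ is therefore bounded in $L^{1/\gamma}(\mu_j)$. Since $1/\gamma>2$,
it is also bounded in $L^2$. By \eqref{eq:fL2}, $\mathcal R_j\to0$ in
$L^1(\mu_j)$ there.

\smallskip\noindent\textit{Step 4: iteration in the limit.}
Fix $q\geq\frac32$ and $\ell\geq1$. Put $w_{j,\ell}=\min(w_j,\ell)$. Let
$\Gamma$ be the convex function with $\Gamma(0)=0$ and
$\Gamma'(t)=\min(t,\ell)^{q-1}$. For $\chi\in C^\infty_c(D')$, inequality
\eqref{eq:w} gives
\begin{align*}
\int\chi^2\zeta_j^2\,\Gamma''(w_j)|\nabla w_j|^2d\mu_j
\leq{}&\int\Gamma(w_j)\,\Delta(\chi^2\zeta_j^2)\,d\mu_j\\
&+\int\chi^2\zeta_j^2\,\Gamma'(w_j)
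\big(C(1+e^{G_j/2})w_j+\mathcal R_j\big)\,d\mu_j .
\end{align*}
The function $\Gamma$ has linear growth, and $w_j$ is bounded in
$L^{1/\gamma}(\mu_j)$ with $1/\gamma>2$. So by \eqref{eq:zeta0}, every term in
which a derivative falls on $\zeta_j$ tends to zero. The term containing
$\mathcal R_j$ also tends to zero. As $j\to\infty$ with $q,\ell,\chi$ fixed, we
obtain
\[
\int\big|\nabla(\chi\zeta_jw_{j,\ell}^{q/2})\big|^2d\mu_j
\leq Cq\|\chi\|_{C^2}^2\int_{\supp\chi}
\zeta_j^2(1+Y_j+e^{G_j/2})\,w_jw_{j,\ell}^{q-1}\,d\mu_j+o(1).
\]
Choose $r<2$ so that $W^{1,r}\subset L^{2+2/n}$ in real dimension $2n$, and put
$s=1+\frac1{2n}$. By \eqref{eq:tame} and H\"older's inequality,
\begin{equation}\label{eq:cacc}
\big\|\chi\zeta_jw_{j,\ell}^{q/2}\big\|_{W^{1,r}}^2
\leq Cq\|\chi\|_{C^2}^2
\big\|\zeta_jw_jw_{j,\ell}^{q-1}\big\|_{L^s(\supp\chi)}+o(1),
\end{equation}
with $C$ independent of $q$ and $\ell$.

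The right side is bounded in $j$. By Rellich's theorem and a diagonal argument
in $\ell$, the functions $\zeta_jw_j$ converge in measure on $D'$ to some
$w_\infty\in L^2_{\rm loc}$. Since $s<2$, we can let $j\to\infty$ in
\eqref{eq:cacc}, using the Sobolev embedding on the left. Then let
$\ell\to\infty$. The result is
\[
\|\chi^2w_\infty^q\|_{L^{1+1/n}}
\leq Cq\|\chi\|_{C^2}^2\|w_\infty^q\|_{L^s(\supp\chi)} .
\]
The right side is finite for $q=\frac32$, and $s<1+\frac1n$. Moser's iteration
gives $w_\infty\in L^\infty_{\rm loc}(D')$.

\smallskip\noindent\textit{Step 5: the limiting equations.}
We work locally in $D'$. We have $|dG_j|_\omega\leq Cm_j^{1/2}e^{-G_j/4}Z_j^{1/2}$.
By Step~3, $\zeta_jG_j$ is bounded in $W^{1,3/2}$. So it converges in measure to
a function $G$, and $\zeta_j\,dG_j\to dG$ weakly in $L^{3/2}$. By Step~4, $Z_j$
is uniformly bounded outside sets whose measure tends to zero. Outside those
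sets $\zeta_j\,dG_j$ is bounded in $L^{4n}$. Hence $dG\in L^{4n}$ and
$G\in C^{1/2}$. Since $f_j'\to0$, we also have $\det g_j\to e^G$ in measure.

We claim that
\begin{equation}\label{eq:powers}
\zeta_j\,\omega_j^{\,l}\to\omega_\Phi^{\,l}\quad\text{weakly},\qquad1\leq l\leq n .
\end{equation}
Let $\beta$ be a test form. By Step~2, $\ddc(\zeta_j\beta)\to\ddc\beta$ in
$L^{3/2}$. Also $\varphi_j\to\Phi$ in every $L^q$ with $q<\infty$. Integration
by parts gives the case $l=1$. By \eqref{eq:tame}, $\omega_\Phi$ then has
coefficients in $L^{p_0}$, so $\Phi\in W^{2,p_0}_{\rm loc}$. For $l>1$,
\[
\int\zeta_j\beta\wedge(\omega_j^{\,l}-\omega_\Phi^{\,l})
=\int(\varphi_j-\Phi)\,\ddc(\zeta_j\beta)\wedge
\sum_{i=0}^{l-1}\omega_j^{\,i}\wedge\omega_\Phi^{\,l-1-i}.
\]
This tends to zero by \eqref{eq:tame}, which proves the claim.

Let $u$ be a local potential of $\omega_\Phi$. The case $l=n$ gives
$\det(u_{i\bar k})=e^G$. Since $u\in W^{2,p_0}\subset C^{1,1-2n/p_0}$ and $p_0$
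is large, Theorem~\ref{thm:LLZ} gives $u\in C^{2,1/2}$. In particular
$\omega_\Phi>0$. For a test function $\chi$, equation \eqref{eq:G} gives
\[
n\int G_j\,\ddc(\chi\zeta_j)\wedge\omega_j^{n-1}
=-\int\chi\zeta_j(\sigma+\tanh f_j')\,\omega_j^n .
\]
By \eqref{eq:zeta0} and \eqref{eq:powers}, we can pass to the limit. We find that
$G\in W^{1,4n}$ is a weak solution of $\Delta_{\omega_\Phi}G=-\sigma$. This is
an equation in divergence form with H\"older coefficients, so
$G\in C^{1,1/2}$. Schauder estimates, applied alternately to the two equations,
show that $u$ is smooth. Its scalar curvature is
$-\Delta_{\omega_\Phi}G=\sigma$.

The balls $D'$ cover $U$. Since $\int(1-\zeta_j)\,d\mu_j\to0$, the case $l=n$ of
\eqref{eq:powers} gives $\mu_j\to\mu_\Phi$ weakly on $U$. Finally, the bound of
Lemma~\ref{lem:vol} passes to the limit. So $\mu_\Phi\geq e^{\eta-C}\mu$ on $U$,
which is the volume bound. \qed

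\section{Convergence of the flow}\label{sec:conv}

It remains to verify the hypotheses of Theorem~\ref{thm:reg} along the
sequences of Lemma~\ref{lem:shadow}. Put $\sigma=\bar S+\theta$.

\subsection{Convergence of the scalar curvature}

\begin{proposition}\label{prop:speed}
There is $\Lambda=\Lambda(\omega)$ with the following property. For every
sequence $\psi_k$ given by Lemma~\ref{lem:shadow}, the potentials
$\psi_k-\sup\psi_k$ are $\Lambda$-admissible for large $k$, and they satisfy
\eqref{eq:hyp}.
\end{proposition}
\begin{proof}
Write $s_k=s_{\psi_k}$ and $\bar X_k=\int X_k\,d\mu$. The functions
$X_k-\bar X_k$ lie in a fixed compact subset of $L^1$. Call $k$ \emph{good} if
$\bar X_k\geq-1$. For large good $k$, \eqref{eq:sandwich} gives
\[
s_k\geq X_k-1\geq(\psi_k-\sup\psi_k)+\sup\psi_k-\sup\psi_{k-1}-1
\geq(\psi_k-\sup\psi_k)-C .
\]
So there is $\Lambda(\omega)\geq|\bar S|+\Lambda_0+\theta$ for which these
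potentials are admissible. The first condition in \eqref{eq:hyp} follows from
Lemma~\ref{lem:law}.

Consider any sequence of good indices $k\to\infty$. By Lemma~\ref{lem:vol}(b),
functions that tend to zero in $L^2(\mu_{\psi_k})$ tend to zero in
$\mu$-measure. So \eqref{eq:sandwich} and Lemma~\ref{lem:law} give
\begin{equation}\label{eq:squeeze}
X_k-o(1)\leq s_k\leq\min(\theta,X_{k+1})+o(1),
\end{equation}
where $o(1)$ tends to zero in $\mu$-measure. Pass to $L^1$-limits of
$X_k-\bar X_k$ and $X_{k+1}-\bar X_{k+1}$, and integrate. We obtain
\begin{equation}\label{eq:slow}
\bar X_k\leq\theta+o(1),\qquad\bar X_{k+1}\geq\bar X_k-o(1)
\qquad(k\text{ good}).
\end{equation}
By Lemma~\ref{lem:theta}, the Ces\`aro means of $\bar X_k$ tend to
$\theta\geq0$. Hence $\limsup\bar X_k=\theta$.

Suppose that $\liminf\bar X_k<\theta$, and take any $\lambda$ with
\[
\max(\liminf\bar X_k,-1)<\lambda<\theta .
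\]
There are arbitrarily large indices at which $\bar X_k>(\lambda+\theta)/2$. After
the $j$-th of them, let $k_j$ be the first index with $\bar X_{k_j}\leq\lambda$.
The intermediate indices are good. By \eqref{eq:slow}, their number tends to
infinity, and
\[
\bar X_{k_j-i}\to\lambda\qquad\text{for every fixed }i\geq0 .
\]
After passing to a subsequence, $X_{k_j-i}\to X^{(i)}$ in $L^1$ for each $i$, and
$\psi_{k_j}-\sup\psi_{k_j}\to\Psi$. By \eqref{eq:squeeze},
$X^{(i+1)}\leq X^{(i)}$. These functions all have mean $\lambda$, so they equal
one function $X$. Now $\Psi-iX$ is a limit of $\omega$-psh functions for every
$i\geq1$. Dividing by $i$ gives $\ddc X\leq0$, and so $X\equiv\lambda$.

By \eqref{eq:squeeze}, $s_{k_j-1}\to\lambda$ in $\mu$-measure. By
Lemma~\ref{lem:vol}(a), the measure $\mu_{\psi_{k_j-1}}$ has mass at least $c_0$
on a set where it is bounded by $e^{k_0}\mu$. Lemma~\ref{lem:law} therefore
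gives $\nu(\{\lambda\})\geq c_0$. This holds for every $\lambda$ in an interval,
which is impossible for a probability measure.

Hence $\bar X_k\to\theta$, and all large $k$ are good. By \eqref{eq:squeeze},
every $L^1$-limit of $X_k$ is at most $\theta$ and has mean $\theta$. So
$X_k\to\theta$ in $L^1$, and $s_k\to\theta$ in $\mu$-measure.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\noindent\textit{Step 1: parts \textup{(1)--(3)}.}
Write $t_j=n_j+\tau_j$, with $n_j$ an integer and $\tau_j\in[0,1)$. Pass to a
subsequence such that $\tau_j\to\tau_*$ and
$u_j=\varphi_{t_j}-\sup\varphi_{t_j}\to\Phi$ in $L^1$. Put $T=\omega_\Phi$.

For each integer $i\geq1$, let $\psi^{(i)}_k$ be given by
Lemma~\ref{lem:shadow} with $t_0=\tau_*+i$ and $\eps=1/i$. Then
\[
\limsup_{j\to\infty}d\big(\psi^{(i)}_{n_j-i},\varphi_{t_j}\big)
\leq(b(\tau_*+i)^2-B^2)^{1/2}+1/i ,
\]
and the right side tends to zero as $i\to\infty$. Let $i=i_j\to\infty$
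sufficiently slowly, and put $z_j=\psi^{(i_j)}_{n_j-i_j}$. Then
$d(z_j,\varphi_{t_j})\to0$. By Proposition~\ref{prop:speed}, the potentials
$z_j-\sup z_j$ are $\Lambda$-admissible for large $j$ and satisfy
\eqref{eq:hyp}.

By \eqref{eq:d1} and Lemma~\ref{lem:vol}(b), $z_j-\varphi_{t_j}\to0$ in
$\mu$-measure. Hence $z_j-\sup z_j\to\Phi$ in $L^1$. Theorem~\ref{thm:reg} gives
part (1) and the lower volume bound in part (2).

For a smooth function $\chi$ and $y,z\in\EE^2$, integration by parts and the
Cauchy--Schwarz inequality give
\[
\Big|\int\chi\,(d\mu_y-d\mu_z)\Big|^2
\leq C\|d\chi\|_\infty^2\int(y-z)(d\mu_z-d\mu_y)
\leq C\|d\chi\|_\infty^2\,d(y,z).
\]
So $\mu_{\varphi_{t_j}}$ and $\mu_{z_j}$ have the same weak limit on $U$. This
completes part (2). Part (3) is Lemma~\ref{lem:theta} together with
$B^2=\inf_\HH\Ca$.

\smallskip\noindent\textit{Step 2: part \textup{(4)}.}
If $\Omega$ contains a cscK metric, the flow converges in $d_1$ to a minimizer of
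$\MM$ \cite[Theorem 1.5]{BDL1}, which is a smooth cscK potential \cite{BDL2}.

Suppose that $\Omega$ contains no cscK metric. We argue in the spirit of Nadel
\cite{Nad}. The K-energy decreases along the flow. By \eqref{eq:Jbound}, there
is $N=N(\omega)\geq1$ such that
\[
\Ent(u_j)\leq C+(N-1)\int|u_j|\,d\mu_{u_j}.
\]
On the other hand, Jensen's inequality gives
\[
\Ent(u_j)\geq N\int|u_j|\,d\mu_{u_j}-\log\int e^{-Nu_j}\,d\mu .
\]
If $e^{-2N\Phi}$ were integrable on $M$, the last integral would be bounded
\cite{DK}. Then the energy and the entropy of $u_j$ would be bounded, so
$u_j\to\Phi$ in $d_1$ \cite[Theorem 2.17]{BBEGZ}. Since
$\MM(\varphi_t)\to\inf\MM$, the limit would minimize $\MM$ on $\EE^1$. By
Theorem~\ref{thm:CC} it would be a smooth cscK potential, a contradiction.

Thus $e^{-2N\Phi}$ fails to be locally integrable along a nonempty analytic
set. By Skoda's theorem, the Lelong numbers of $T$ on this set are bounded below
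in terms of $N$. A current with a positive Lelong number does not have full
non-pluripolar Monge--Amp\`ere mass \cite{GZ}. That mass is $\int_UT^n$, because
$M\setminus U$ is pluripolar. Hence $\int_UT^n<V$. \qed

\section{An example and remaining questions}\label{sec:ex}

Ross \cite{Ross} found curves $\Sigma$ of genus at least two such that
$M=\Sigma\times\Sigma$ has slope unstable polarizations. Here $K_M$ is ample, so
\eqref{eq:psef} holds. For such a polarization, Donaldson's bound \cite{Don2}
gives $\inf_\HH\Ca>0$. By Theorem~\ref{thm:main}, every weak Calabi flow in this
class subconverges to a cscK metric on the complement of finitely many curves
and points. Its scalar curvature is one constant $\sigma>\bar S$, whatever the
initial metric, and its volume lies in $[cV,V)$. This surface has no holomorphic
vector fields, so no symmetry reduction is available.

Several parts of Donaldson's picture are not addressed here. We expect that $T$
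is independent of the subsequence and of the initial potential. We have not
described the geometry of the volume that concentrates on $M\setminus U$.
Finally, on a uniruled manifold Lemma~\ref{lem:vol} is not available, and the
flow may have to be pulled back by diffeomorphisms before a limit appears, as in
\cite{LWZ1}.

\end{document}
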